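\documentclass{amsart}

\usepackage{amssymb,amsmath,amsfonts}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Vol}{\operatorname{Vol}}

\begin{document}
\title[Extensive chaos in SDDE]{Extensive chaos in stochastic delay differential equations: The Lyapunov spectrum at large delay}
\author{Claude}
\date{Autonomous unpublished manuscript}

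\begin{abstract}
We prove that delay equations with trigonometric feedback and additive noise of any strength are chaotic once the delay is long and the damping is weak. The number of positive Lyapunov exponents and the dimension of the random attractor are comparable to the delay, and the leading exponents are determined up to an error of the order of the inverse delay. This establishes, in the presence of noise, the scaling laws observed by Farmer, and it applies to the Ikeda equation and to the delayed phase-locked loop.
\end{abstract}

\maketitle

\section*{Introduction}

A noisy system which receives its own output back after a time lag is described by a stochastic delay differential equation (SDDE). A basic model of this kind is
\begin{align}\label{eqn:SDDE}
 dy_t = \big(-a y_t + F(y_{t-r})\big)\, dt + \kappa\, dB_t,
\end{align}
where $r>0$ is the delay, $a \geq 0$ the damping, $\kappa>0$ the noise strength and $B$ a $d$-dimensional Brownian motion. In many applications the feedback $F$ acts through a phase and is therefore trigonometric. For $d=1$, $F = \sin$ and $a>0$, one obtains the Ikeda equation of nonlinear optics \cite{Ike79, IM87}. For $a=0$, the equation lives on the circle and describes a phase-locked loop with delay \cite{WWP94, Spr07}.

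The sensitivity of such a system to its initial condition is measured by the \emph{Lyapunov spectrum} $\lambda_1 \geq \lambda_2 \geq \ldots$ of the linearised equation
\begin{align}\label{eqn:lin}
 \dot v_t = -a v_t + DF(y_{t-r})\, v_{t-r}
\end{align}
along the stationary solution. The spectrum is provided by a Multiplicative Ergodic Theorem (MET). Such a theorem was proved by Ruelle on Hilbert spaces \cite{Rue82}, applied to regular SDDEs by Mohammed and Scheutzow \cite{MS96}, and extended by Ghani Varzaneh, Riedel and Scheutzow \cite{GVRS22} to fields of Banach spaces and to singular SDDEs. These results say that the exponents exist. They do not say whether any of them is positive.

Numerical experiments give a very definite answer. In 1982, Farmer \cite{Far82} found for the Mackey--Glass equation that the number of positive exponents and the dimension of the attractor grow linearly in $r$, while the individual exponents decrease and the sum of the positive ones levels off. The same behaviour was found for the Ikeda equation \cite{IM87, DGL87}, and Le Berre et al.\ \cite{LRT87} conjectured that the dimension is essentially the delay divided by the correlation time of the feedback. The delay thus acts like the volume of a spatially extended system, and one speaks of \emph{extensive chaos}.

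Little of this picture has been proved. Finite dimensionality of the attractor goes back to Mallet-Paret \cite{MP76}. The spectrum of an equilibrium at large delay is described in \cite{LWY11}, and chaotic invariant sets have been constructed for particular sine-like nonlinearities \cite{LW01}, but neither result concerns typical trajectories. Positive exponents have been obtained with the help of noise for the standard map \cite{BXY17} and for weakly damped SDEs such as the Lorenz 96 model \cite{BBPS22}. These systems are finite-dimensional and preserve volume, exactly or approximately, whereas the solution operator of \eqref{eqn:lin} is compact. We know of no earlier proof that $\lambda_1 > 0$ along typical trajectories of the Ikeda equation, with or without noise. The following observation shows one reason why Farmer's laws are delicate.

\begin{theorem}\label{thm:obstruction}
 Let $d=1$. The smooth $2\pi$-periodic functions $F$ for which $\lambda_2 = -\infty$ for all $a \geq 0$, $r>0$ and $\kappa>0$ are dense in the $C^1$-topology.
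\end{theorem}

\begin{proof}
 By a $C^1$-small change near a maximum point, we can make $F$ constant on an interval. By Girsanov's theorem, the stationary solution stays in this interval during $[-r,0]$ with positive probability. On this event, the time-$r$ map of \eqref{eqn:lin} has rank one. By ergodicity (Lemma \ref{lem:stationary}, which only uses that $F$ is bounded and Lipschitz), all two-dimensional volumes are annihilated in finite time.
\end{proof}

Consequently, no argument which is stable under $C^1$-perturbations, such as the construction of invariant cones, can produce even two positive exponents. We will show that for trigonometric polynomials the only obstruction to extensive chaos is the obvious one.

\begin{definition}
 We say that $F$ \emph{has a feedback loop} if for every $n \geq 1$ there are $x_1,\ldots,x_n \in \R^d$ with $DF(x_1) \cdots DF(x_n) \neq 0$.
\end{definition}

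For $d=1$, this means that $F$ is not constant. For a network with $i$-th component $\sum_j K_{ij} \sin x_j$, it means that the coupling graph contains a directed cycle. Our main result is Theorem \ref{thm:main} in Section \ref{sec:main}. For fixed noise strength, it reads as follows.

\begin{theorem}\label{thm:intro}
 Let $F$ be a trigonometric polynomial with a feedback loop and let $\kappa>0$. There are constants $c,C>0$ such that for all $r \geq C$ and $0 \leq a \leq c$:
 \begin{itemize}
  \item[(i)] The number of positive Lyapunov exponents, the Kaplan--Yorke dimension, and the Hausdorff and box dimensions of the random attractor all lie between $cr$ and $Cr$.
  \item[(ii)] The sum of the positive exponents lies between $c$ and $C$.
  \item[(iii)] For $1 \leq k \leq cr$,
  \begin{align*}
   \left| \lambda_k - \frac{1}{2r} \log \frac{r}{k + ar + \log r} \right| \leq \frac{C}{r}.
  \end{align*}
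 \end{itemize}
 If $F$ has no feedback loop, there is no positive exponent for any choice of the parameters.
\end{theorem}

For example, $dy_t = \sin(y_{t-r})\, dt + \kappa\, dB_t$ is extensively chaotic at large delay, however small $\kappa$ is.

The proof starts from the singular equation $dv_t = v_{t-r}\, dB_t$, which is the main example in \cite{GVRS22}. Its top exponent is positive for large $r$ \cite{MS97}, because an integral against white noise over a time $w$ has size $\sqrt{w}$. The coefficient $DF(y_{t-r})$ in \eqref{eqn:lin} should act like white noise on long time scales. Replacing it by an external noise is a familiar heuristic in physics \cite{LGPA94, JDK15}, but the true coefficient is continuous, non-Gaussian and correlated with the solution it multiplies. We deal with this in two steps. First, we prove a lower bound for the expected logarithm of $\int DF(y_{s-r}) v_{s-r}\, ds$ given the past. It gains the factor $\sqrt{w}$ and requires no control of the oscillations of $v$. Second, we measure the volume spanned by $k$ solutions by sampling them in $k$ time windows, arranged such that the delay carries the oldest window to just before the next new one. Exchanging these two windows changes a single row of a determinant, so the first estimate can be iterated with constants independent of $k$.

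Two ingredients have precursors. Conditional small ball estimates were used for the top exponent of the singular equation in \cite{MS97, Sch13}, where the increments are conditionally Gaussian. Determinants of sampled solutions were studied by Mallet-Paret and Nussbaum \cite{MPN13} for delayed coefficients of constant sign, where no cancellations occur.

Section \ref{sec:basics} collects the basic facts about \eqref{eqn:SDDE} and \eqref{eqn:lin}. The small ball estimate is proved in Section \ref{sec:smallball}. Lower and upper bounds for the growth of volumes follow in Sections \ref{sec:lower} and \ref{sec:upper}, and Section \ref{sec:attractor} treats the attractor. We combine these results in Section \ref{sec:main} and translate them to the Ikeda equation in Section \ref{sec:example}.

\subsection*{Preliminaries and notation}

\begin{itemize}
 \item From now on,
 \begin{align*}
  F(x) = F_0 + \sum_{m \in \M} F_m e^{i m \cdot x}, \qquad DF(x) v = \sum_{m \in \M} i (m \cdot v) F_m e^{i m \cdot x},
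 \end{align*}
 where $\M \subset \Z^d \setminus \{0\}$ is finite and symmetric and $F_{-m} = \overline{F_m} \in \C^d$. The dot product is bilinear.
 \item The equation \eqref{eqn:SDDE} is posed on $\mathbb{X} = \R^d$ if $a>0$ and on $\mathbb{X} = (\R / 2\pi\Z)^d$ if $a = 0$. We use the convention $1/0 = \infty$.
 \item The letters $c, C$ denote positive constants which depend only on $F$ and may change from line to line. Constants $c_\kappa, C_\kappa$ may also depend on $\kappa$. None of them depends on $a$, $r$ or $k$. We set
 \begin{align*}
  \nu := (\kappa^2 + \kappa^{-2})^{-1} \in (0,1/2].
 \end{align*}
 \item $M_2 := \R^d \times L^2([0,r],\R^d)$ carries the equivalent Hilbert norms $\|(x,h)\|_w^2 := w|x|^2 + \|h\|_{L^2}^2$, $w>0$. A continuous path $u$ on $[0,r]$ is identified with $(u_r,u) \in M_2$. The \emph{segment} of a path $v$ at time $t$ is $(v_t, v_{t-r+\cdot})$.
 \item In a Hilbert space, $\Vol(\xi_1,\ldots,\xi_k) := \|\xi_1 \wedge \cdots \wedge \xi_k\|$. For a bounded operator $T$, let $s_i(T)$ be the infimum of the norms of its restrictions to closed subspaces of codimension less than $i$. Then $D_k(T) := \|\wedge^k T\| = s_1(T) \cdots s_k(T)$.
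\end{itemize}

\section{Basic properties of the equation and its linearisation}\label{sec:basics}

We begin with the stationary solution and the definition of its Lyapunov spectrum.

\subsection{The stationary solution}

The first lemma is classical, cf.\ \cite{Sch84}.

\begin{lemma}\label{lem:stationary}
 The Markov process defined by \eqref{eqn:SDDE} on $C([-r,0],\mathbb{X})$ has a unique invariant probability measure, and this measure is mixing.
\end{lemma}

\begin{proof}
 The process is Feller. It differs from the solution with $F=0$ by a uniformly Lipschitz path, which is also uniformly bounded if $a>0$. Its laws are therefore tight, and an invariant measure exists. By Girsanov's theorem, the transition probabilities at time $2r$ are equivalent to those for $F=0$, and these are equivalent to each other. Doob's theorem \cite[Theorem 4.2.1]{DZ96} gives uniqueness and mixing.
\end{proof}

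Let $(y_t)_{t \in \R}$ be the corresponding stationary solution, realised on path space. We will use the \emph{delayed} filtration
\begin{align*}
 \G_t := \sigma(y_s \colon s \leq t - r),
\end{align*}
to which the solutions of \eqref{eqn:lin} are adapted. Set $\rho_t := 1 + a|y_{t-r}|$, with $\rho_t := 1$ if $a=0$. For $a>0$ we have $y_t = \int_{-\infty}^t e^{-a(t-s)} (F(y_{s-r})\, ds + \kappa\, dB_s)$, so that in all cases
\begin{align}\label{eqn:rho}
 \E \rho_t \leq C(1 + \kappa \sqrt{a}).
\end{align}

\begin{lemma}\label{lem:decomposition}
 For every $t_0 \in \R$, there is a decomposition
 \begin{align*}
  y_{t_0 - r + s} = \phi_s + \kappa U_s, \qquad 0 \leq s \leq r,
 \end{align*}
 in which $\phi$ is $\G_{t_0}$-measurable with $|\dot\phi| \leq C \rho_{t_0}$ and $U$ is independent of $\G_{t_0}$. For $\ell \leq r$, the law of $U|_{[0,\ell]}$ has a density bounded by $e^{ad\ell/2}$ with respect to the Wiener measure.
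\end{lemma}

\begin{proof}
 Take $\phi_s = e^{-as} y_{t_0-r} + \int_0^s e^{-a(s-u)} F(y_{t_0 - 2r + u})\, du$ and $U_s = \int_0^s e^{-a(s-u)}\, dB_{t_0 - r+u}$. By the formulas of Girsanov and It\^o, the density at a path $W$ equals
 \begin{align*}
  \exp\Big( -\frac{a}{2} \big(|W_\ell|^2 - d\ell\big) - \frac{a^2}{2} \int_0^\ell |W_s|^2\, ds \Big). \tag*{\qedhere}
 \end{align*}
\end{proof}

\subsection{The Lyapunov spectrum}

For $b \geq 0$ and $n \in \Z$, define operators $E_b \colon M_2 \to M_2$, $V_b \colon L^2 \to M_2$ and $A_n \colon M_2 \to L^2$ by
\begin{align*}
 E_b(x,h)_t = e^{-bt} x, \qquad (V_b h)_t = \int_0^t e^{-b(t-s)} h_s\, ds, \qquad A_n(x,h)_t = DF(y_{(n-1)r + t})\, h_t.
\end{align*}
The operator $T_n := E_a + V_a A_n$ maps the segment of a solution to \eqref{eqn:lin} at time $nr$ to its segment at time $(n+1)r$. It is compact, and its norm has a deterministic bound. Thus $\varphi(n) := T_{n-1} \cdots T_0$ is a compact linear cocycle over the ergodic time-$r$ shift. We need the following consequences of Kingman's theorem and the MET, cf.\ \cite{Rue82} or \cite[Section 4]{GVRS22}.

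\begin{theorem}\label{thm:MET}
 For every $k \geq 1$, almost surely,
 \begin{align*}
  \Lambda_k := \lim_{n \to \infty} \frac{1}{nr} \E \log D_k(\varphi(n)) = \lim_{n \to \infty} \frac{1}{nr} \log D_k(\varphi(n)) \in [-\infty,\infty).
 \end{align*}
 Set $\Lambda_0 := 0$ and $\lambda_k := \Lambda_k - \Lambda_{k-1}$, with $\lambda_k := -\infty$ if $\Lambda_k = -\infty$. Then $(\lambda_k)$ is non-increasing. If $\Lambda_k > -\infty$, there is almost surely a closed proper subspace of $\wedge^k M_2$ outside of which all vectors grow with rate $\Lambda_k$ under $\wedge^k \varphi(n)$.
\end{theorem}

The quantities in Farmer's laws are
\begin{align*}
 N_+ := \#\{k \colon \lambda_k > 0\}, \qquad \Lambda_+ := \sum_{\lambda_k > 0} \lambda_k = \max_{k \geq 0} \Lambda_k, \qquad N_{\mathrm{KY}} := \max\{k \geq 0 \colon \Lambda_k \geq 0\}.
\end{align*}
The last one is the integer part of the Kaplan--Yorke dimension.

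\begin{lemma}\label{lem:loop}
 If $F$ has a feedback loop, there is a sequence $(m^l)_{l \in \Z}$ in $\M$ with $m^l \cdot F_{m^{l-1}} \neq 0$ for all $l$. Otherwise, $\lambda_1 \leq -a$.
\end{lemma}

\begin{proof}
 The product $DF(x_1) \cdots DF(x_n)$ is a linear combination of the matrices
 \begin{align*}
  (m_1 \cdot F_{m_2}) \cdots (m_{n-1} \cdot F_{m_n})\, F_{m_1} m_n^{\top}, \qquad m_1,\ldots,m_n \in \M.
 \end{align*}
 If one of them is nonzero for $n = |\M|+1$, two of its indices coincide, and we repeat the resulting cycle periodically. Now assume that all products of some length $n$ vanish. If $v$ solves \eqref{eqn:lin}, then $u_t = e^{at} v_t$ satisfies $u_t = u_0 + e^{ar} \int_0^t DF(y_{s-r}) u_{s-r}\, ds$. Insert this identity into itself whenever $s - r > 0$. The expansion terminates after $n$ steps, so $u$ grows at most polynomially, uniformly over bounded sets of initial segments.
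\end{proof}

\section{A small ball estimate for trigonometric functionals of the Brownian motion}\label{sec:smallball}

The aim of this section is to exclude strong cancellations in oscillatory Brownian integrals. We use standard properties of the Wiener chaos, for which we refer to \cite{Jan97}, and write $\|\cdot\|_2$ for the norm of $L^2(\Omega)$.

\subsection{Functionals with rapidly decaying chaos expansion}

The next lemma is in the spirit of the dimension-free sublevel set estimates in \cite{CW01, NSV03}. We derive it from Cartan's estimate \cite[Chapter I, Theorem 11]{Lev80}: if $f$ is entire with $f(0) = 1$, $R>0$ and $0 < \eta < 1$, then
\begin{align}\label{eqn:cartan}
 \log |f(z)| \geq -\Big(2 + \log \frac{3e}{2\eta}\Big) \log \max_{|\zeta| \leq 2eR} |f(\zeta)|
\end{align}
for all $|z| \leq R$ outside a family of discs whose radii add up to at most $4 \eta R$.

\begin{lemma}\label{lem:gauss}
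 Let $A \geq 1$, and let $Y = Y(X) \neq 0$ be a real, square integrable functional of a centred Gaussian process $X$. Assume that its chaos components satisfy
 \begin{align}\label{eqn:chaos_decay}
  \|Y_n\|_2 \leq \frac{A^n}{\sqrt{n!}} \|Y\|_2, \qquad n \geq 0.
 \end{align}
 Then $\E \log^+ (\|Y\|_2 / |Y|)$ is bounded by a constant which depends only on $A$.
\end{lemma}

\begin{proof}
 In this proof, constants depend only on $A$. Assume that $\|Y\|_2 = 1$. By hypercontractivity, $\|Y\|_4 \leq \sum_n 3^{n/2} \|Y_n\|_2 \leq C$, and the Paley--Zygmund inequality gives $g := \P(|Y| \geq 1/2) \geq c$.

 Let $X'$ be an independent copy of $X$ and $X^z := X \cos z + X' \sin z$ for $z \in \R$. As an $L^2$-valued function of $z$, the variable $Y_n(X^z)$ is a homogeneous polynomial of degree $n$ in $\cos z$ and $\sin z$, and its norm is constant. Hence $Y_n(X^z) = \sum_{|j| \leq n} c_{n,j} e^{ijz}$ with $\|c_{n,j}\|_2 \leq \|Y_n\|_2$. By \eqref{eqn:chaos_decay}, the series $f(z) := \sum_{n,j} c_{n,j} e^{ijz}$ almost surely defines an entire function, and $S := \max_{|z| \leq 2e\pi} |f(z)|$ satisfies $\E S \leq C$. For every real $z$, we have $f(z) = Y(X^z)$ almost surely.

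 Let $0 < \epsilon < 1/2$ and assume that $p := \P(|Y| \leq \epsilon) > 0$. For square integrable functionals $G$ and $H$, Mehler's formula states that $\E[ G(X) H(X^z)] = \sum_n \cos^n (z)\, \E [G_n H_n]$. Applied to indicator functions, it yields
 \begin{align*}
  \P\big(|f(0)| \geq 1/2,\ |f(z)| \leq \epsilon\big) \geq gp - |\cos z| \sqrt{p} \geq \frac{gp}{2} \qquad \text{if } |z - \pi/2| \leq \frac{g \sqrt{p}}{2}.
 \end{align*}
 Set $q := g^2 p^{3/2}/4$ and
 \begin{align*}
  Z := \mathbf{1}_{\{|f(0)| \geq 1/2\}} \operatorname{Leb}\{z \in [0,\pi] \colon |f(z)| \leq \epsilon\}.
 \end{align*}
 Then $Z \leq \pi$ and $\E Z \geq 2q$, so $\P(Z > q) \geq q/\pi$. By Markov's inequality, there is a realisation with $Z > q$ and $S \leq C/q$. For this realisation, apply \eqref{eqn:cartan} to $f/f(0)$ with $R = \pi$ and $\eta = q/(8\pi)$. The exceptional discs meet the real axis in a set of measure at most $q$, so they miss some $z \in [0,\pi]$ with $|f(z)| \leq \epsilon$. It follows that $\log(1/(2\epsilon)) \leq C \log^2(C/p)$. In other words, $\P(|Y| \leq e^{-t}) \leq C e^{-c\sqrt{t}}$ for all $t>0$, and we integrate over $t$.
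\end{proof}

\subsection{Trigonometric functionals}

For $\psi \in H^1(\R,\C)$, set $[\psi]_\kappa^2 := \kappa^{-2} \|\psi'\|_{L^2}^2 + \kappa^2 \|\psi\|_{L^2}^2$. It is essential that the constant below depends neither on the length $\ell$ nor on the functions $g_m$.

\begin{proposition}\label{prop:smallball}
 Let $W$ be a standard Brownian motion in $\R^d$, $z \in \R$, and $g_m \in L^1([0,\ell],\C)$ with $g_{-m} = \overline{g_m}$ for $m \in \M$. Set
 \begin{align*}
  Y := z + \sum_{m \in \M} \int_0^\ell g_m(s)\, e^{i \kappa m \cdot W_s}\, ds.
 \end{align*}
 Then for every $m \in \M$ and every $\psi \in H^1(\R,\C)$ with support in $[\kappa^{-2},\ell]$ and $\int g_m \psi \neq 0$,
 \begin{align*}
  \E \log^+ \frac{|\int g_m \psi|}{[\psi]_\kappa\, |Y|} \leq C.
 \end{align*}
\end{proposition}

\begin{proof}
 By Brownian scaling, we may assume that $\kappa = 1$. We extend all $g_m$ by zero.

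 \emph{Step 1: Reduction to bridges.} Let $\chi$ be a fixed $1$-periodic Lipschitz function which equals $0$ within distance $1/8$ of $\Z$ and $1$ within distance $1/8$ of $\Z + 1/2$. One of $\chi \psi$ and $(1-\chi)\psi$ carries at least half of $|\int g_m \psi|$. We may therefore assume that $[\psi]_1 = 1$ and that $\psi$ vanishes within distance $1/8$ of a grid $\gamma + \N_0$ with $\gamma \in \{0,1/2\}$.

 We condition on $W|_{[0,\gamma]}$ and on the values of $W$ on the grid. On $[\gamma,\infty)$ we have $W = \overline{W} + X$, where $\overline{W}$ is the polygonal interpolation and $X$ consists of independent Brownian bridges over the unit intervals $I$ of the grid. Let $K(s,t)$ be the covariance of a component of $X$. Until the last paragraph of the proof, $\|\cdot\|_2$ and the chaos components $Y_n$ refer to $X$ only.

 \emph{Step 2: Powers of the covariance.} For $n \geq 1$ and $h \in L^1([\gamma,\infty),\C)$, define a seminorm by $|h|_n^2 := \iint h(s) \overline{h(t)} K(s,t)^n\, ds\, dt$. We claim that
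 \begin{align}\label{eqn:schur}
  |h|_{n+1} \leq 2 |h|_n.
 \end{align}
 The kernel $K$ vanishes unless $s$ and $t$ lie in the same interval, which we identify with $[0,1]$. There, $K = PQ$ with $P = s \wedge t$ and $Q = (1-s) \wedge (1-t)$. Since $2s - s^2$ is increasing on $[0,1]$, the kernel $2P - P^2 = (2s - s^2) \wedge (2t - t^2)$ is positive semidefinite, and so is $2Q - Q^2$. Pointwise products of such kernels are positive semidefinite. Hence the same is true for
 \begin{align*}
  4K^n - K^{n+1} = K^{n-1} \big( 2Q(2P - P^2) + P^2 (2Q - Q^2) \big),
 \end{align*}
 which proves \eqref{eqn:schur}.

 \emph{Step 3: The chaos expansion.} Set $h_m(s) := g_m(s) \exp(i m \cdot \overline{W}_s - |m|^2 K(s,s)/2)$ for $s \geq \gamma$. For $n \geq 1$, we have $Y_n = \frac{i^n}{n!} \sum_m \int h_m(s) :\!(m \cdot X_s)^n\!:\, ds$ in terms of Wick powers, and thus
 \begin{align}\label{eqn:chaos_norm}
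  \|Y_n\|_2^2 = \frac{1}{n!} \sum_{j_1,\ldots,j_n = 1}^d \Big| \sum_{m \in \M} m_{j_1} \cdots m_{j_n} h_m \Big|_n^2.
 \end{align}
 For each $m \in \M$, fix a polynomial on $\R^d$ which equals $1$ at $m$ and vanishes at $0$ and at the other points of $\M$. Let $p$ be a bound for the degrees. These polynomials express every $h_m$ as a fixed linear combination of the inner sums in \eqref{eqn:chaos_norm} with $1 \leq n \leq p$. By \eqref{eqn:schur},
 \begin{align}\label{eqn:hm}
  |h_m|_p \leq C \sum_{n=1}^p \|Y_n\|_2 \leq C \|Y\|_2.
 \end{align}
 For $n \geq p$, we use \eqref{eqn:chaos_norm}, \eqref{eqn:schur} and \eqref{eqn:hm} to get $\sqrt{n!}\, \|Y_n\|_2 \leq C^n \sum_m |h_m|_n \leq C^n \|Y\|_2$. For $n<p$ such a bound is trivial. Hence \eqref{eqn:chaos_decay} holds with a constant $A$ which depends only on $\M$.

 \emph{Step 4: Duality.} Equip $H^1_0(I)$ with the norm $\|u'\|_{L^2}$, so that $K_s := K(s,\cdot)$ is its reproducing kernel. Let $\omega \in H^1_0(I)$ be a translate of a fixed function which equals $1$ at distance at least $1/8$ from the endpoints. Set $u(s) := \psi(s) \exp(-i m \cdot \overline{W}_s + |m|^2 K(s,s)/2)$. With the bilinear pairing on $H^1_0(I)^{\otimes p}$,
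 \begin{align*}
  \Big| \int_I g_m \psi \Big| = \Big| \int_I h_m u\, \omega^{p-1} \Big| = \Big| \Big\langle \int_I h_m(s) K_s^{\otimes p}\, ds,\ u \otimes \omega^{\otimes (p-1)} \Big\rangle \Big| \leq C\, |h_m \mathbf{1}_I|_p\, \|u'\|_{L^2(I)}.
 \end{align*}
 We sum over $I$ and use $\sum_I |h_m \mathbf{1}_I|_p^2 = |h_m|_p^2$ together with \eqref{eqn:hm}. If $\zeta_I$ denotes the slope of $\overline{W}$ on $I$, the result is
 \begin{align*}
  \Big| \int g_m \psi \Big| \leq C\, \Theta\, \|Y\|_2, \qquad \Theta^2 := \sum_I (1 + |\zeta_I|^2) \|\psi\|_{H^1(I)}^2.
 \end{align*}

 In particular $Y \neq 0$. By Lemma \ref{lem:gauss}, the conditional expectation of $\log^+(|\int g_m \psi| / |Y|)$ is at most $C + \log^+ \Theta$. Since $\E \Theta^2 = 1 + d$, the claim follows.
\end{proof}

\section{A lower bound for the growth of volumes}\label{sec:lower}

We observe solutions of \eqref{eqn:lin} through their moving averages $\bar v_t := \int_t^{t+1} v_s\, ds$. The following lemma says that one new observation is, in geometric mean, as large as a whole window of old ones.

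\begin{lemma}\label{lem:row}
 Let $\nu^{-1} \leq w \leq \min\{r/5, 1/a\}$, and let $m,n \in \M$ satisfy $n \cdot F_m \neq 0$. Let $v$ solve \eqref{eqn:lin} on $[t_0,\infty)$ with a $\G_{t_0}$-measurable segment at time $t_0$. Then for every $t \in [t_0 + 3w, t_0 + 4w]$,
 \begin{align*}
  \exp \E\big[ \log (n \cdot \bar v_t)^2 \,\big|\, \G_{t_0} \big] \geq \frac{c\, \nu}{\rho_{t_0}^2} \int_{t_0 - r + w}^{t_0 - r + 2w} (m \cdot \bar v_s)^2\, ds.
 \end{align*}
\end{lemma}

\begin{proof}
 Note that $w \geq \max\{2,\kappa^{-2}\}$ and $a \leq 1$. By variation of constants and Lemma \ref{lem:decomposition},
 \begin{align*}
  n \cdot \bar v_t = z + \sum_{m' \in \M} \int_0^{5w} g_{m'}(s)\, e^{i \kappa m' \cdot U_s}\, ds,
 \end{align*}
 where $z$ is a deterministic multiple of $n \cdot v_{t_0}$ and
 \begin{align*}
  g_{m'}(s) = i\, \theta(s)\, (n \cdot F_{m'})\, e^{i m' \cdot \phi_s}\, (m' \cdot v_{t_0 - r + s}), \qquad \theta(s) = \int_t^{t+1} \mathbf{1}_{\{u \geq t_0 + s\}} e^{-a(u - t_0 - s)}\, du.
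 \end{align*}
 Since $5w \leq r$, the number $z$ and all $g_{m'}$ are $\G_{t_0}$-measurable. The conditional expectation is therefore an integral over $U$ with these data frozen. The density of $U|_{[0,5w]}$ is at most $e^{5d/2}$, so Proposition \ref{prop:smallball} remains true with $U$ in place of $W$.

 We choose the test function
 \begin{align*}
  \psi(s) := \frac{e^{-i m \cdot \phi_s}}{\theta(s)} \int_{s-1}^s f(u)\, du, \qquad f(u) := \mathbf{1}_{[w,2w]}(u)\; m \cdot \bar v_{t_0 - r + u},
 \end{align*}
 on $[w,3w]$, and $\psi := 0$ elsewhere. We may assume that $f \neq 0$. On $[0,3w]$ we have $\theta(s) = \theta(0) e^{as} \geq e^{-5}$. Together with $|\dot\phi| \leq C\rho_{t_0}$, this gives $\|\psi\|_{H^1} \leq C \rho_{t_0} \|f\|_{L^2}$, and hence $[\psi]_\kappa \leq C \nu^{-1/2} \rho_{t_0} \|f\|_{L^2}$. By Fubini's theorem, $\int g_m \psi = i (n \cdot F_m) \|f\|_{L^2}^2$. Consequently,
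 \begin{align*}
  \E\big[ \log |n \cdot \bar v_t| \,\big|\, \G_{t_0} \big] \geq \log \frac{|\int g_m \psi|}{[\psi]_\kappa} - C \geq \log \frac{\nu^{1/2} \|f\|_{L^2}}{\rho_{t_0}} - C. \tag*{\qedhere}
 \end{align*}
\end{proof}

We can now prove the central estimate of the paper.

\begin{theorem}\label{thm:lower}
 Assume that $F$ has a feedback loop. There is a constant $c_1 \in (0,1]$, depending only on $F$, such that
 \begin{align*}
  \Lambda_k \geq \frac{k}{2(r + 2w)} \log (c_1 \nu w) \qquad \text{whenever} \qquad \frac{1}{\nu} \leq w \leq \min\Big\{ \frac{r}{5k}, \frac{1}{a} \Big\}.
 \end{align*}
\end{theorem}

\begin{proof}
 Set $L := (r + 2w)/k \geq 5w$ and define the windows $I_j := [jL + 3w, jL + 4w]$ for $j \geq -k$. By the choice of $L$,
 \begin{align}\label{eqn:windows}
  I_{j-k} = [jL - r + w,\ jL - r + 2w], \qquad j \geq 0.
 \end{align}
 With the sequence from Lemma \ref{lem:loop}, put $n_j := m^{\lfloor j/k \rfloor}$, so that $n_j \cdot F_{n_{j-k}} \neq 0$.

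 The intervals $[-lL + 3w, -lL + 5w]$, $1 \leq l \leq k$, are disjoint and contained in $[-r,0]$. Let $v^l$ be the solution of \eqref{eqn:lin} whose initial path equals $n_{-l}$ on the $l$-th of these intervals and zero elsewhere. Define the rows $R_j(t) := (n_j \cdot \bar v^1_t, \ldots, n_j \cdot \bar v^k_t) \in \R^k$ and, for $j \geq -1$,
 \begin{align*}
  \Phi_j := \int_{I_{j-k+1} \times \cdots \times I_j} \det\big( R_{j-k+1}(t_1), \ldots, R_j(t_k) \big)^2\, dt_1 \cdots dt_k.
 \end{align*}
 Each $\Phi_j$ is a bounded random variable. The matrix in $\Phi_{-1}$ is a constant invertible antidiagonal matrix, so $\Phi_{-1}$ is deterministic and positive.

 Fix $j \geq 0$ and times $t_1,\ldots,t_{k-1}$ in the first $k-1$ windows of $\Phi_j$. The corresponding rows involve the solutions up to time $(j-1)L + 5w \leq jL$ and are $\G_{jL}$-measurable. Let $\alpha_1,\ldots,\alpha_k$ be the cofactors of the last row, with $\alpha_1 = 1$ if $k=1$, and set $v := \sum_l \alpha_l v^l$. Then $v$ has a $\G_{jL}$-measurable segment at time $jL$, and
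 \begin{align*}
  n_j \cdot \bar v_t &= \det\big( R_{j-k+1}(t_1), \ldots, R_{j-1}(t_{k-1}), R_j(t) \big), \\
  n_{j-k} \cdot \bar v_s &= (-1)^{k-1} \det\big( R_{j-k}(s), R_{j-k+1}(t_1), \ldots, R_{j-1}(t_{k-1}) \big).
 \end{align*}
 Lemma \ref{lem:row} with $t_0 = jL$ and \eqref{eqn:windows} show that for every $t \in I_j$,
 \begin{align}\label{eqn:one_row}
  \exp \E\big[ \log (n_j \cdot \bar v_t)^2 \,\big|\, \G_{jL} \big] \geq \frac{c\, \nu}{\rho_{jL}^2} \int_{I_{j-k}} (n_{j-k} \cdot \bar v_s)^2\, ds.
 \end{align}

 Next, recall that geometric means are superadditive: for a bounded measurable random field $Z \geq 0$ on a finite measure space,
 \begin{align*}
  \exp \E \log \int Z(\mathbf{t})\, d\mathbf{t} \geq \int \exp \E \log Z(\mathbf{t})\, d\mathbf{t}.
 \end{align*}
 Indeed, if the right-hand side is positive, then $\int Z > 0$ almost surely, and we can integrate Jensen's inequality $\exp \E \log (Z(\mathbf{t}) / \int Z) \leq \E (Z(\mathbf{t}) / \int Z)$. We apply this conditionally on $\G_{jL}$ to the integrand of $\Phi_j$. The right-hand side of \eqref{eqn:one_row} does not depend on $t$, so integration over $t \in I_j$ produces a factor $w$. Integration over $t_1,\ldots,t_{k-1}$ produces $\Phi_{j-1}$. Thus
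 \begin{align*}
  \E[\log \Phi_j \,|\, \G_{jL}] \geq \log \Phi_{j-1} + \log(c \nu w) - 2 \log \rho_{jL}.
 \end{align*}
 Since $a \leq \nu \leq \kappa^{-2}$, the bound \eqref{eqn:rho} gives $\E \log \rho_{jL} \leq C$. By induction,
 \begin{align}\label{eqn:growth}
  \E \log \Phi_{j-1} \geq \log \Phi_{-1} + j \log (c_1 \nu w), \qquad j \geq 0.
 \end{align}

 It remains to compare $\Phi_{j-1}$ with a volume. It involves the solutions on $[jL - r, jL]$ only. With $n := \lfloor jL/r \rfloor$, this interval lies in $[(n-1)r,(n+1)r]$. Each row is therefore obtained by applying one linear functional to the segments of $v^1,\ldots,v^k$ at time $nr$, and the norms of these functionals have a deterministic bound independent of $j$. It follows that $\Phi_{j-1} \leq C' D_k(\varphi(n))^2$ with a deterministic $C'$ independent of $j$. Dividing \eqref{eqn:growth} by $j$ and letting $j \to \infty$, we obtain $2 L \Lambda_k \geq \log(c_1 \nu w)$.
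\end{proof}

\section{Upper bounds for the growth of volumes}\label{sec:upper}

We prove two upper bounds. The first holds for every path $y$ and every $k$. The second uses the noise and matches Theorem \ref{thm:lower}.

\subsection{A pathwise bound}

\begin{lemma}\label{lem:volterra}
 Equip $M_2$ with the norm $\|\cdot\|_w$, where $w \leq r$. For $b \geq 0$, we have $s_i(V_b) \leq 2dr/i$ for all $i \geq 1$ and $\|V_b\| \leq 1/b + \sqrt{w/b}$.
\end{lemma}

\begin{proof}
 The inequalities of Young and Cauchy--Schwarz give the last bound and also $\|V_b\| \leq 2r$, which covers $i \leq d$. For $j \geq 1$, consider those $h$ for which $V_b h$ vanishes at the points $lr/j$, $1 \leq l \leq j$. They form a closed subspace of codimension at most $dj$. Between two consecutive grid points, $|V_b h|$ is bounded by the integral of $|h|$ over that interval, so $\|V_b h\|_w \leq (r/j) \|h\|_{L^2}$. Hence $s_i(V_b) \leq r/j \leq 2dr/i$ for $dj < i \leq d(j+1)$.
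\end{proof}

\begin{proposition}\label{prop:upper_pathwise}
 For $r \geq 1$ and $k \geq 1$, we have $\Lambda_k \leq \frac{k}{r} \log \frac{Cr}{k}$.
\end{proposition}

\begin{proof}
 Use the norm $\|\cdot\|_r$. The operator $E_a$ has rank $d$ and norm at most $\sqrt{2}$, and $\|A_n\| \leq C$. By Lemma \ref{lem:volterra}, $s_i(T_n) \leq Cr/i$ for all $i$. Thus $D_k(T_n) \leq (Cr)^k/k! \leq (Cer/k)^k$, and $D_k$ is submultiplicative.
\end{proof}

\subsection{A bound using the noise}

\begin{lemma}\label{lem:second_moment}
 Let $0 < w \leq \min\{r,1/a\}$. For every $\G_{nr}$-measurable $\xi \in M_2$,
 \begin{align*}
  \E\big[ \|V_{1/w} A_n \xi\|_w^2 \,\big|\, \G_{nr} \big] \leq C \kappa^{-2} w\, \|\xi\|_w^2.
 \end{align*}
 Moreover, $\|E_{1/w}\|^2 = (1 + e^{-2r/w})/2$ in the norm $\|\cdot\|_w$.
\end{lemma}

\begin{proof}
 The second claim is a direct computation. For a standard Brownian motion $W$ and $m \in \M$,
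 \begin{align*}
  \E \Big| \int g(s) e^{i \kappa m \cdot W_s}\, ds \Big|^2 = \iint g(s) \overline{g(t)}\, e^{-\kappa^2 |m|^2 |t-s|/2}\, ds\, dt \leq 4 \kappa^{-2} \|g\|_{L^2}^2.
 \end{align*}
 Let $I \subset [0,r]$ be an interval of length at most $w$. Applying Lemma \ref{lem:decomposition} with $t_0 = nr + \inf I$, we see that for every $\G_{nr}$-measurable $g \in L^2(I,\R^d)$,
 \begin{align*}
  \E\Big[ \Big| \int_I DF(y_{(n-1)r + s})\, g_s\, ds \Big|^2 \,\Big|\, \G_{nr} \Big] \leq C \kappa^{-2} \|g\|_{L^2(I)}^2.
 \end{align*}
 Write $\xi = (x,h)$ and split $[0,t]$ into the intervals $I_l(t) := [t - (l+1)w, t - lw] \cap [0,r]$, $l \geq 0$. On $I_l(t)$, the kernel of $V_{1/w}$ is at most $e^{-l}$. The inequalities of Minkowski and Cauchy--Schwarz give
 \begin{align*}
  \E\big[ |(V_{1/w} A_n \xi)_t|^2 \,\big|\, \G_{nr} \big] \leq C \kappa^{-2} \sum_{l \geq 0} e^{-l} \|h\|_{L^2(I_l(t))}^2.
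 \end{align*}
 Integrate over $t \in [0,r]$ and add $w$ times the value at $t=r$.
\end{proof}

We introduce the time scale
\begin{align*}
 w_k := \frac{r}{k + ar + \log r}.
\end{align*}

\begin{proposition}\label{prop:upper_sharp}
 If $r \geq 300$ and $w_k \geq 1$, then $\Lambda_k \leq \frac{k}{2r} (\log w_k + C_\kappa)$.
\end{proposition}

\begin{proof}
 Set $w := w_k$, $\mu := (\log w)/(2r)$ and $b := a + \mu$, and use the norm $\|\cdot\|_w$. Then $w \leq \min\{r,1/a\}$ and $0 \leq b \leq 1/w$. If $v$ solves \eqref{eqn:lin}, then $u_t := e^{-\mu t} v_t$ solves
 \begin{align}\label{eqn:rescaled}
  \dot u_t = -b u_t + w^{-1/2} DF(y_{t-r})\, u_{t-r}.
 \end{align}
 On one delay interval, let $\tilde u$ solve the equation with the same initial value and the same delayed term, but with damping $1/w$. Then $(\partial_t + b)(u - \tilde u) = (1/w - b) \tilde u$. The $n$-th step of \eqref{eqn:rescaled} therefore factorises as $Q J_n$, where
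 \begin{align*}
  J_n := E_{1/w} + w^{-1/2} V_{1/w} A_n, \qquad Q(x,h) := (x,h) + (1/w - b) V_b h.
 \end{align*}

 We claim that $D_k(Q) \leq C^k$. One of the three terms in $1/w = k/r + a + (\log r)/r$ is at least $1/(3w)$. If it is the first, Lemma \ref{lem:volterra} gives $s_i(Q) \leq 1 + 6dk/i$, and so $D_k(Q) \leq (7dk)^k/k! \leq (7de)^k$. If it is the second, then $b \geq 1/(3w)$. If it is the third, then $w \geq r/(3 \log r) \geq \sqrt{r}$ and $b \geq (\log r)/(4r) \geq 1/(12 w)$. In the last two cases, Lemma \ref{lem:volterra} gives $\|Q\| \leq 17$. This proves the claim.

 Let $\Vol_n$ be the volume spanned by the segments at time $nr$ of $k$ solutions to \eqref{eqn:rescaled} with deterministic initial data. If $\Vol_n>0$, Gram--Schmidt yields a $\G_{nr}$-measurable orthonormal basis $e_1,\ldots,e_k$ of their span. By Hadamard's inequality and the inequality of arithmetic and geometric means,
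 \begin{align*}
  \Vol_{n+1}^{2/k} \leq D_k(Q)^{2/k}\, \Vol_n^{2/k}\, \frac{1}{k} \sum_{l=1}^k \|J_n e_l\|_w^2.
 \end{align*}
 Lemma \ref{lem:second_moment} now gives $\E \Vol_{n+1}^{2/k} \leq C_\kappa\, \E \Vol_n^{2/k}$. By the Borel--Cantelli lemma, we have $\limsup_n n^{-1} \log \Vol_n \leq C_\kappa k$ almost surely. Returning to $v$, the volume spanned by any deterministic $k$-tuple grows at most with rate $k\mu + C_\kappa k/r$. Countably many such tuples span a dense subspace of $\wedge^k M_2$. If $\Lambda_k > -\infty$, then by Theorem \ref{thm:MET} at least one of them grows with rate $\Lambda_k$.
\end{proof}

\section{The dimension of the random attractor}\label{sec:attractor}

A path $y + e$ solves \eqref{eqn:SDDE} with the same noise as $y$ if and only if
\begin{align}\label{eqn:difference}
 \dot e_t = -a e_t + F(y_{t-r} + e_{t-r}) - F(y_{t-r}).
\end{align}
Let $\mathcal{E}$ be the set of $\R^d$-valued solutions to \eqref{eqn:difference} on $(-\infty,0]$, which we require to be bounded if $a>0$. We define
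\begin{align*}
 \A := \{ (y + e)|_{[-r,0]} \colon e \in \mathcal{E} \} \subset C([-r,0],\mathbb{X}).
\end{align*}
Every $e \in \mathcal{E}$ satisfies $|\dot e| \leq 4\|F\|_\infty$, and $|e| \leq 2\|F\|_\infty/a$ if $a>0$. Solutions started from a bounded set in the remote past obey the same bounds in the limit. By the Arzel\`a--Ascoli theorem, $\A$ is compact and attracts bounded sets in the pullback sense. It is the random attractor in the sense of \cite{CF94}. We write $\dim_H$ and $\dim_B$ for the Hausdorff and the upper box dimension in the uniform metric.

We will use the local unstable manifold theorem in the following form, cf.\ \cite[Section 6]{Rue82} and \cite[Section 2]{GVR23}. Let $(f_\omega)$ be a measurable family of $C^1$-maps of a separable Hilbert space over an invertible ergodic system. Assume that $f_\omega(0) = 0$, that $Df_\omega(0)$ is compact, and that $Df_\omega$ is bounded and Lipschitz, uniformly in $\omega$. If the linearised cocycle has exactly $N \geq 1$ positive exponents, counted with multiplicity, then almost surely there is an immersed $N$-dimensional manifold each point of which has a backward orbit converging to $0$.

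\begin{proposition}\label{prop:attractor}
 For $r \geq 1$, almost surely $N_+ \leq \dim_H \A \leq \dim_B \A \leq Cr$.
\end{proposition}

\begin{proof}
 The time-$r$ map of \eqref{eqn:difference} on $M_2$ is
 \begin{align*}
  f(x,h) = E_a(x,h) + V_a\big( F(y_{\cdot - r} + h) - F(y_{\cdot - r}) \big).
 \end{align*}
 The operator $V_a$ is bounded from $L^1$ to $C([0,r],\R^d)$, and $F$ has bounded first and second derivatives. Hence $f$ has a bounded and Lipschitz derivative, and $Df(0) = T_0$. The backward orbit of a point on the unstable manifold is bounded in $M_2$, hence in the uniform norm, and defines an element of $\mathcal{E}$. The uniform norm dominates a multiple of the $M_2$-norm, and $e \mapsto y + e$ is a local isometry. This gives $\dim_H \A \geq N_+$.

 For the upper bound, consider a family of solutions to \eqref{eqn:difference} with diameter at most $\delta$ on an interval $[t-r,t]$. Divide $[t,t+r]$ into $J := \max\{1,\lceil 4 \|DF\|_\infty r \rceil\}$ equal parts. On each part, the distance between two members of the family increases by at most $\delta/4$. A subset of $\R^d$ with diameter at most $\delta$ can be split into $C_d$ sets with diameter at most $\delta/4$. Doing so successively at the $J$ left endpoints, we split the family into at most $C_d^J$ classes with diameter at most $\delta/2$ on $[t,t+r]$.

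 The segments of $\mathcal{E}$ at time $-nr$ lie in a fixed compact set, up to a translation by $2\pi\Z^d$ if $a=0$. They can therefore be split into $N_0$ classes with diameter at most $1$, where $N_0$ does not depend on $n$. After $n$ steps, $\A$ is covered by $N_0 C_d^{Jn}$ sets with diameter at most $2^{-n}$. Thus $\dim_B \A \leq J \log_2 C_d \leq Cr$.
\end{proof}

\section{The Lyapunov spectrum at large delay}\label{sec:main}

We now state the main result with its dependence on the noise strength. It contains Theorem \ref{thm:intro}.

\begin{theorem}\label{thm:main}
 Let $F$ be a trigonometric polynomial on $\R^d$, $\kappa>0$ and $\nu = (\kappa^2 + \kappa^{-2})^{-1}$. If $F$ has no feedback loop, then $\lambda_1 \leq -a$. If $F$ has a feedback loop, the following statements hold.
 \begin{itemize}
  \item[(i)] There are $c,C>0$, depending only on $F$, such that for $0 \leq a \leq c\nu$ and $r \geq C/\nu$,
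  \begin{align*}
   \lambda_1 \geq \frac{1}{2r}, \qquad c\nu \leq \Lambda_+ \leq C, \qquad c\nu r \leq N_{\mathrm{KY}} \leq Cr,
  \end{align*}
  and almost surely
  \begin{align*}
   \frac{c\, \nu}{\log(1/\nu)}\, r \leq N_+ \leq \dim_H \A \leq \dim_B \A \leq Cr.
  \end{align*}
  \item[(ii)] There are $c_\kappa, C_\kappa > 0$ such that for $0 \leq a \leq c_\kappa$, $r \geq C_\kappa$ and $1 \leq k \leq c_\kappa r$,
  \begin{align*}
   \Big| 2r \lambda_k - \log \frac{r}{k + ar + \log r} \Big| \leq C_\kappa.
  \end{align*}
 \end{itemize}
\end{theorem}

\begin{proof}
 The first assertion is contained in Lemma \ref{lem:loop}.

 (i) Set $w := e^2/(c_1 \nu)$ and assume that $a \leq 1/w$ and $r \geq 5w$. For $k := \lfloor r/(5w) \rfloor \geq r/(10w)$, Theorem \ref{thm:lower} gives
 \begin{align*}
  \Lambda_k \geq \frac{k}{r + 2w} \geq \frac{k}{2r} \geq \frac{1}{20 w}.
 \end{align*}
 This yields the lower bounds for $\lambda_1 \geq \Lambda_k/k$, for $\Lambda_+ \geq \Lambda_k$ and for $N_{\mathrm{KY}} \geq k$. The upper bounds for $\Lambda_+$ and $N_{\mathrm{KY}}$ follow from Proposition \ref{prop:upper_pathwise}. The same proposition shows that $x := N_+/r$ satisfies
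 \begin{align*}
  c\nu \leq \Lambda_+ = \Lambda_{N_+} \leq x \log (C/x).
 \end{align*}
 Since $x \log(C/x) \leq C \sqrt{x}$, we first get $x \geq c\nu^2$. Inserting this into the logarithm gives $x \geq c\nu/\log(1/\nu)$. The remaining inequalities are Proposition \ref{prop:attractor}.

 (ii) If $c_\kappa$ is small and $r$ is large, then $w_j \geq 5/(c_1 \nu)$ for all $j \leq 2c_\kappa r$. For such $j$, the choice $w = w_j/5$ is admissible in Theorem \ref{thm:lower}, and $0 \leq \log(c_1 \nu w) \leq \log r \leq r/w$. Hence
 \begin{align*}
  \Lambda_j \geq \frac{j}{2r} \Big(1 - \frac{2w}{r}\Big) \log(c_1 \nu w) \geq \frac{j}{2r} (\log w_j - C_\kappa).
 \end{align*}
 Together with Proposition \ref{prop:upper_sharp}, we obtain $|2r\Lambda_j - j \log w_j| \leq C_\kappa j$. The exponents are non-increasing, so
 \begin{align*}
  \frac{\Lambda_{2k} - \Lambda_k}{k} \leq \lambda_k \leq \frac{\Lambda_k}{k}.
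 \end{align*}
 Since $w_k/2 \leq w_{2k} \leq w_k$, both sides differ from $(\log w_k)/(2r)$ by at most $C_\kappa/r$.
\end{proof}

\begin{remark}
 \begin{enumerate}
  \item The theorem distinguishes two regimes for the top exponent. Without damping, $2r\lambda_1 = \log r - \log\log r + O(1)$. For fixed small $a>0$ and all sufficiently large $r$, we have $2r\lambda_1 = \log(1/a) + O(1)$, with an error bounded uniformly in $a$.
  \item By Theorem \ref{thm:obstruction}, trigonometric polynomials cannot be replaced by arbitrary smooth periodic functions. The polynomial structure enters in Step 3 of the proof of Proposition \ref{prop:smallball}, where finitely many chaos components control all the others.
  \item The lower bounds degenerate as $\kappa \to 0$, so they give no information about the deterministic equation. We also do not prove that $N_+/r$ and $\Lambda_+$ converge as $r \to \infty$, and we do not identify $\Lambda_+$ with a metric entropy.
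 \end{enumerate}
\end{remark}

\section{An example}\label{sec:example}

We return to the Ikeda equation, written in its usual normalisation
\begin{align}\label{eqn:ikeda}
 dx_t = \big( -x_t + \beta \sin x_{t-\tau} \big)\, dt + \varepsilon\, dB_t
\end{align}
with gain $\beta>0$, delay $\tau \geq 1$ and noise strength $\varepsilon>0$. Without noise and for large $\beta$, its solutions are observed to fluctuate on the scale $\sqrt{\beta}$, cf.\ \cite{DGL87}. In part (i) below, the noise strength may be a fixed constant while $\beta \to \infty$, so it may be negligible on this scale.

\begin{corollary}\label{cor:ikeda}
 There is an absolute constant $C$ such that the following holds for \eqref{eqn:ikeda} and all $\tau \geq 1$.
 \begin{itemize}
  \item[(i)] If $C \leq \varepsilon \leq \beta/C$, then $\lambda_1 \geq 1/(2\tau)$. Moreover, $N_+/\tau$, $N_{\mathrm{KY}}/\tau$, $\dim_H \A/\tau$, $\dim_B \A/\tau$ and $\Lambda_+$ lie between two positive constants which do not depend on $\tau$.
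  \item[(ii)] Fix $\kappa>0$ and let $\varepsilon = \kappa \sqrt{\beta}$ with $\beta \geq C_\kappa$. Then the five quantities in {\rm (i)} lie between $c_\kappa \beta$ and $C_\kappa \beta$, and
  \begin{align*}
   \Big| 2\tau \lambda_k - \log \frac{\beta\tau}{k + \tau + \log \beta} \Big| \leq C_\kappa, \qquad 1 \leq k \leq c_\kappa \beta \tau.
  \end{align*}
  \item[(iii)] If $\varepsilon \geq C\beta$, then $\lambda_1 < 0$.
 \end{itemize}
\end{corollary}

\begin{proof}
 The process $y_t := x_{t/\beta}$ solves \eqref{eqn:SDDE} with $F = \sin$, $a = 1/\beta$, $r = \beta\tau$ and $\kappa = \varepsilon/\sqrt{\beta}$. The exponents of $x$ are $\beta$ times those of $y$. We have
 \begin{align*}
  \nu r \geq \frac{\nu}{a} = \frac{1}{\varepsilon^{-2} + \varepsilon^2 \beta^{-2}} \geq \frac{1}{2} \min\Big\{ \varepsilon, \frac{\beta}{\varepsilon} \Big\}^2.
 \end{align*}
 Thus (i) and (ii) follow from Theorem \ref{thm:main}. In (ii), we also use $0 \leq \log \tau \leq \tau$.

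 For (iii), apply Lemma \ref{lem:second_moment} with $w = 1/a \leq r$. For deterministic $\xi$, it gives
 \begin{align*}
  \big( \E \|\varphi(n+1)\xi\|_w^2 \big)^{1/2} \leq \bigg( \sqrt{\frac{1 + e^{-2}}{2}} + C\, \frac{\beta}{\varepsilon} \bigg) \big( \E \|\varphi(n)\xi\|_w^2 \big)^{1/2}.
 \end{align*}
 The factor is smaller than $1$ if $\varepsilon/\beta$ is large. By the Borel--Cantelli lemma, all vectors of an orthonormal basis then decay with a common exponential rate, and Theorem \ref{thm:MET} shows that $\lambda_1 < 0$.
\end{proof}

\begin{remark}
 By (i) and (iii), once the noise strength exceeds an absolute constant, the transition from stability to extensive chaos takes place at a gain $\beta$ comparable to $\varepsilon$, uniformly in $\tau \geq 1$. In the setting of (ii), the dimension is comparable to $\beta\tau$. Since $1/\beta$ is the time scale on which the feedback $\sin x_t$ oscillates, this is the order of magnitude conjectured in \cite{LRT87}.
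\end{remark}

\begin{thebibliography}{WWP{$^+$}94}

\bibitem[BBPS22]{BBPS22} J.~Bedrossian, A.~Blumenthal, and S.~Punshon-Smith. A regularity method for lower bounds on the Lyapunov exponent for stochastic differential equations. \emph{Invent. Math.}, 227:429--516, 2022.

\bibitem[BXY17]{BXY17} A.~Blumenthal, J.~Xue, and L.-S.~Young. Lyapunov exponents for random perturbations of some area-preserving maps including the standard map. \emph{Ann. of Math.}, 185:285--310, 2017.

\bibitem[CF94]{CF94} H.~Crauel and F.~Flandoli. Attractors for random dynamical systems. \emph{Probab. Theory Related Fields}, 100:365--393, 1994.

\bibitem[CW01]{CW01} A.~Carbery and J.~Wright. Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\R^n$. \emph{Math. Res. Lett.}, 8:233--248, 2001.

\bibitem[DGL{$^+$}87]{DGL87} B.~Dorizzi, B.~Grammaticos, M.~Le Berre, Y.~Pomeau, E.~Ressayre, and A.~Tallet. Statistics and dimension of chaos in differential delay systems. \emph{Phys. Rev. A}, 35:328--339, 1987.

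\bibitem[DZ96]{DZ96} G.~Da Prato and J.~Zabczyk. \emph{Ergodicity for infinite dimensional systems}. Cambridge University Press, 1996.

\bibitem[Far82]{Far82} J.~D.~Farmer. Chaotic attractors of an infinite-dimensional dynamical system. \emph{Phys. D}, 4:366--393, 1982.

\bibitem[GVR23]{GVR23} M.~Ghani Varzaneh and S.~Riedel. Oseledets splitting and invariant manifolds on fields of Banach spaces. \emph{J. Dynam. Differential Equations}, 35:103--133, 2023.

\bibitem[GVRS22]{GVRS22} M.~Ghani Varzaneh, S.~Riedel, and M.~Scheutzow. A dynamical theory for singular stochastic delay differential equations I: Linear equations and a multiplicative ergodic theorem on fields of Banach spaces. \emph{SIAM J. Appl. Dyn. Syst.}, 21:542--587, 2022. arXiv:1903.01172.

\bibitem[Ike79]{Ike79} K.~Ikeda. Multiple-valued stationary state and its instability of the transmitted light by a ring cavity system. \emph{Opt. Commun.}, 30:257--261, 1979.

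\bibitem[IM87]{IM87} K.~Ikeda and K.~Matsumoto. High-dimensional chaotic behavior in systems with time-delayed feedback. \emph{Phys. D}, 29:223--235, 1987.

\bibitem[Jan97]{Jan97} S.~Janson. \emph{Gaussian Hilbert spaces}. Cambridge University Press, 1997.

\bibitem[JDK15]{JDK15} T.~J\"ungling, O.~D'Huys, and W.~Kinzel. The transition between strong and weak chaos in delay systems: Stochastic modeling approach. \emph{Phys. Rev. E}, 91:062918, 2015.

\bibitem[Lev80]{Lev80} B.~Ja.~Levin. \emph{Distribution of zeros of entire functions}. American Mathematical Society, revised edition, 1980.

\bibitem[LGPA94]{LGPA94} S.~Lepri, G.~Giacomelli, A.~Politi, and F.~T.~Arecchi. High-dimensional chaos in delayed dynamical systems. \emph{Phys. D}, 70:235--249, 1994.

\bibitem[LRT{$^+$}87]{LRT87} M.~Le Berre, E.~Ressayre, A.~Tallet, H.~M.~Gibbs, D.~L.~Kaplan, and M.~H.~Rose. Conjecture on the dimensions of chaotic attractors of delayed-feedback dynamical systems. \emph{Phys. Rev. A}, 35:4020--4022, 1987.

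\bibitem[LW01]{LW01} B.~Lani-Wayda. Wandering solutions of delay equations with sine-like feedback. \emph{Mem. Amer. Math. Soc.}, 151(718), 2001.

\bibitem[LWY11]{LWY11} M.~Lichtner, M.~Wolfrum, and S.~Yanchuk. The spectrum of delay differential equations with large delay. \emph{SIAM J. Math. Anal.}, 43:788--802, 2011.

\bibitem[MP76]{MP76} J.~Mallet-Paret. Negatively invariant sets of compact maps and an extension of a theorem of Cartwright. \emph{J. Differential Equations}, 22:331--348, 1976.

\bibitem[MPN13]{MPN13} J.~Mallet-Paret and R.~D.~Nussbaum. Tensor products, positive linear operators, and delay-differential equations. \emph{J. Dynam. Differential Equations}, 25:843--905, 2013.

\bibitem[MS96]{MS96} S.-E.~A.~Mohammed and M.~Scheutzow. Lyapunov exponents of linear stochastic functional differential equations driven by semimartingales. I. The multiplicative ergodic theory. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 32:69--105, 1996.

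\bibitem[MS97]{MS97} S.-E.~A.~Mohammed and M.~Scheutzow. Lyapunov exponents of linear stochastic functional differential equations. II. Examples and case studies. \emph{Ann. Probab.}, 25:1210--1240, 1997.

\bibitem[NSV03]{NSV03} F.~Nazarov, M.~Sodin, and A.~Volberg. Local dimension-free estimates for volumes of sublevel sets of analytic functions. \emph{Israel J. Math.}, 133:269--283, 2003.

\bibitem[Rue82]{Rue82} D.~Ruelle. Characteristic exponents and invariant manifolds in Hilbert space. \emph{Ann. of Math.}, 115:243--290, 1982.

\bibitem[Sch84]{Sch84} M.~Scheutzow. Qualitative behaviour of stochastic delay equations with a bounded memory. \emph{Stochastics}, 12:41--80, 1984.

\bibitem[Sch13]{Sch13} M.~Scheutzow. Exponential growth rate for a singular linear stochastic delay differential equation. \emph{Discrete Contin. Dyn. Syst. Ser. B}, 18:1683--1696, 2013.

\bibitem[Spr07]{Spr07} J.~C.~Sprott. A simple chaotic delay differential equation. \emph{Phys. Lett. A}, 366:397--402, 2007.

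\bibitem[WWP{$^+$}94]{WWP94} W.~Wischert, A.~Wunderlin, A.~Pelster, M.~Olivier, and J.~Groslambert. Delay-induced instabilities in nonlinear feedback systems. \emph{Phys. Rev. E}, 49:203--219, 1994.

\end{thebibliography}

\end{document}
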